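\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\JJ{\mathbb J}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cX{\mathcal X}
\def\bH{\mathbf H}
\def\bE{\mathbf E}
\def\bphi{\boldsymbol\phi}
\def\bpsi{\boldsymbol\psi}
\def\bl{\boldsymbol\ell}
\def\NA{\mathrm{NA}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Coupled scalar curvature equations, properness and K-stability}
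\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for the coupled constant scalar curvature K\"ahler (cscK) equations of Datar--Pingali. For any tuple of K\"ahler classes on a compact K\"ahler manifold, a solution exists if and only if the coupled K-energy is reduced proper. For ample classes, a solution exists if and only if the tuple is equivariantly uniformly K-stable. This is the uniform Yau--Tian--Donaldson correspondence for the coupled equations, with no restriction on the automorphism group. The main step is that finite energy minimizers are smooth. Its proof has two parts. We first treat all but one of the metrics as a singular twisting form in a scalar curvature type equation. We then prove a Laplacian estimate for the remaining Monge--Amp\`ere equations which uses no derivative of the twisting potential. As an application we characterize solvability of the scalar curvature equation with B-field on surfaces, when the B-field has nonzero degree.
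\end{abstract}

\maketitle

\section{Introduction}

The existence of a canonical metric in a single K\"ahler class is now well understood. By the work of Chen--Cheng \cite{CC1,CC2,CC3}, a cscK metric exists when Mabuchi's K-energy is proper. Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru} have turned properness into algebraic stability conditions. One can also ask for canonical metrics in several classes at once. Hultgren--Witt Nystr\"om \cite{HWN} introduced coupled K\"ahler--Einstein metrics, for classes whose sum is $\pm c_1(X)$. Datar--Pingali \cite{DP} found a moment map for the Fano case, and it led them to a system which makes sense for arbitrary classes.

Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq2$. Let $\alpha_0,\dots,\alpha_m$ be K\"ahler classes, $m\geq 1$, and put $V_i=\alpha_i^n$. K\"ahler forms $\omega_i\in\alpha_i$ are \emph{coupled cscK} if
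\begin{equation}\label{ccsck}
\frac{\omega_0^n}{V_0}=\frac{\omega_1^n}{V_1}=\dots=\frac{\omega_m^n}{V_m},
\qquad
S(\omega_0)=\tr_{\omega_0}(\omega_1+\dots+\omega_m)+c.
\end{equation}
Here $S$ is the scalar curvature and the constant $c$ is determined by the classes. Datar and Pingali defined K-polystability for this system, and proposed that stability should govern existence as in the Yau--Tian--Donaldson conjecture. We prove the analytic form and the uniform algebraic form of this correspondence.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item The system \eqref{ccsck} has a smooth solution.
\item The coupled K-energy is reduced proper.
\item The tuple $(\alpha_0,\dots,\alpha_m)$ is geodesically stable.
\end{enumerate}
Any two solutions differ by an element of the reduced automorphism group of $X$.
\end{thm}

\begin{thm}\label{ytd}
Let $\alpha_i=c_1(L_i)$ with $L_i$ ample. Then \eqref{ccsck} has a smooth solution if and only if $(X;L_0,\dots,L_m)$ is equivariantly uniformly K-stable.
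\end{thm}

The terms are made precise in Definitions \ref{rp} and \ref{uks}. If the reduced automorphism group is trivial, the last condition is plain uniform K-stability. The heart of both theorems is the following regularity result. In it $\cM$ is the coupled K-energy, and $\Gamma$ is a compact group of reduced automorphisms, possibly trivial, which preserves the reference forms $\theta_i\in\alpha_i$.

\begin{thm}\label{reg}
Let $(\phi_0,\dots,\phi_m)$ minimize $\cM$ among $\Gamma$-invariant tuples of finite energy, with $\sup\phi_i=0$. Then the $\phi_i$ are smooth, the forms $\omega_i=\theta_i+dd^c\phi_i$ solve \eqref{ccsck}, and
\[
\omega_i\geq C_0^{-1}\theta_i,\qquad \|\phi_i\|_{C^k}\leq C_k\quad(k\geq0).
\]
The constants $C_k$ depend only on $k$, the reference forms and an upper bound for the entropy of $\phi_0$.
\end{thm}

We follow the scheme by which W.~He \cite{He} carried the theorem of Chen--Cheng to Sasaki manifolds, combining pluripotential theory with estimates for the scalar curvature type equation
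\begin{equation}\label{flex}
S(\omega)=\tr_\omega\beta+\mathrm{const},\qquad \beta=\beta_0+dd^cf\geq0 .
\end{equation}
These estimates depend on $f$ only through an integral $\int e^{-qf}$. In \cite{CC3,He} this is used to control the automorphisms at the end of the continuity path. We use it for a different purpose, taking $f=\phi_1+\dots+\phi_m$. Potentials of finite energy have all exponential moments, so the estimates apply although nothing is yet known about the regularity of $\omega_1,\dots,\omega_m$. They show that the common volume form of a minimizer has density $e^{G-f}$, with $G\in W^{1,p}$ for all $p<\infty$.

This does not yet control $\phi_1,\dots,\phi_m$. The estimate of Chen--He \cite{CH} requires a $W^{1,p}$ bound for the whole exponent $G-f$, which contains the unknowns. The next estimate removes this circularity.

\begin{thm}\label{lap}
Let $\theta$ be a K\"ahler form, and let $\psi,G,f$ be smooth functions such that $\theta+dd^c\psi>0$ and
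\[
(\theta+dd^c\psi)^n=e^{G-f}\theta^n,\qquad dd^cf\geq-A\theta,\qquad |\psi|+|G|+|f|\leq A.
\]
For every $r\geq3$, the norm $\|n+\Delta_\theta\psi\|_{L^r}$ is bounded in terms of $\theta$, $A$, $r$ and $\|\nabla G\|_{L^{2nr}}$.
\end{thm}

\begin{rmk}
The proof of Theorem \ref{lap} joins the integral method of \cite{CH} with P\u aun's device for quasi-plurisubharmonic terms \cite{Pa,BBEGZ}. The two fit together because $f$ cancels from the one integral that has to be integrated by parts against the reference metric. The penalization in the proof of Theorem \ref{reg} comes from \cite[Section 5]{CC2}; see also \cite[Section 5.2]{He}. The passage from regularity to properness follows Darvas--Rubinstein \cite{DR}. The passage to test configurations follows Berman--Boucksom--Jonsson \cite{BBJ} and Li \cite{Li}, and uses Trusiani's regularization theorem \cite{Tru}.
\end{rmk}

Earlier existence results for \eqref{ccsck} concern special situations. For coupled K\"ahler--Einstein metrics a Ding functional is available; see \cite{HWN} and the stability criteria of Fujita--Hashimoto \cite{FH} and Aoi--Nakamura \cite{AN}. For general classes, Datar--Pingali \cite{DP} treated small K-polystable deformations of a given solution, and Mete \cite{Me} obtained nonexistence results on ruled surfaces. The closest work is the recent series of Futaki--Shi \cite{FS} on the coupled K-energy, its slope formula, coercivity and uniform K-stability. We claim no priority for the functional and its formal properties, or for the implications that start from a solution. We include their proofs and use no result of \cite{FS}. What is new, to our knowledge, is that properness and uniform K-stability produce a solution.

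In the Appendix we apply Theorem \ref{main} to the equations of Schlitzer--Stoppa \cite{ScS} and Scarpa--Stoppa \cite{SS} for complexified K\"ahler classes on surfaces.

\section{Preliminaries on the coupled K-energy}

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, $\Ric(\omega)=-dd^c\log\omega^n$ and $S(\omega)=\tr_\omega\Ric(\omega)$. We write $\Delta_\omega u=\tr_\omega dd^cu$ and $|\nabla u|^2_\omega=\tr_\omega(du\wedge d^cu)$. Constants $C$ may change from line to line.

\subsection{The energy functionals}
Fix K\"ahler forms $\theta_i\in\alpha_i$, and let $\cH_i$ be the space of smooth $u$ with $\theta_{i,u}:=\theta_i+dd^cu>0$. Put $\MA_i(u)=V_i^{-1}\theta_{i,u}^n$ and $\mu_i=\MA_i(0)$. Let $E_i$ be the primitive of $\MA_i$ with $E_i(0)=0$. Aubin's functionals and the entropy are
\begin{gather*}
I_i(u,v)=\int_X(u-v)\big(\MA_i(v)-\MA_i(u)\big),\qquad I_i(u)=I_i(u,0),\\
J_i(u)=\int_Xu\,\mu_i-E_i(u),\qquad H_i(u)=\int_X\log\frac{\MA_i(u)}{\mu_i}\,\MA_i(u).
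\end{gather*}
We drop the index when $i=0$. For a smooth closed real $(1,1)$-form $\chi$, put $\underline\chi=n[\chi]\cdot\alpha_0^{n-1}/V_0$ and
\[
\JJ_\chi(u)=\frac1{V_0}\sum_{k=0}^{n-1}\int_Xu\,\chi\wedge\theta_0^k\wedge\theta_{0,u}^{n-1-k}-\underline\chi\,E(u),\qquad u\in\cH_0 .
\]
Its differential is $(\tr_{\theta_{0,u}}\chi-\underline\chi)\MA(u)$. Comparing differentials gives
\begin{equation}\label{shift}
\JJ_{\chi+dd^c\psi}(u)=\JJ_\chi(u)+\int_X\psi\,\big(\MA(u)-\mu_0\big).
\end{equation}
If $\chi=\theta_{0,v}$ with $v\in\cH_0$, then $\JJ_\chi-\JJ_\chi(v)$ is Aubin's functional $I-J$ based at $\chi$. Hence
\begin{equation}\label{ij}
\JJ_\chi(u)-\JJ_\chi(v)\geq\frac{I(u,v)}{n+1}.
\end{equation}

The K-energy of $\alpha_0$ is $\cK=H-\JJ_{\Ric(\theta_0)}$. The K-energy $\cK_i$ of $\alpha_i$ is defined in the same way. For $\bphi=(\phi_0,\dots,\phi_m)$ in $\bH=\prod_i\cH_i$, the \emph{coupled K-energy} is
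\[
\cM(\bphi)=\cK(\phi_0)+\sum_{i=1}^m\cB_i(\bphi),\qquad
\cB_i(\bphi)=\JJ_{\theta_i}(\phi_0)+\int_X\phi_i\MA(\phi_0)-E_i(\phi_i).
\]
It vanishes at $0$ and depends only on the forms $\omega_i=\theta_{i,\phi_i}$. Its variation is
\begin{equation}\label{var}
\delta\cM=-\int_X\delta\phi_0\Big(S(\omega_0)-\sum_{i\geq1}\tr_{\omega_0}\omega_i-c\Big)\MA(\phi_0)
+\sum_{i\geq1}\int_X\delta\phi_i\big(\MA(\phi_0)-\MA_i(\phi_i)\big).
\end{equation}
So its critical points are the solutions of \eqref{ccsck}.

\subsection{The metric completion}
Let $\cE_i$ be the space of $\theta_i$-plurisubharmonic (psh) functions of finite energy. It is the completion of $\cH_i$ for Darvas's distance $d_1$, which we normalize by $d_1(u,u+1)=1$. We use the following facts in each class, omitting the index.

\begin{itemize}
\item[(F1)] \cite{Da,DR,BDL} The distance $d_1(u,v)$ is comparable to $\int|u-v|(\MA(u)+\MA(v))$, and $E$ is $1$-Lipschitz. If $E(u)=0$ or $\sup u=0$, then $1+d_1(0,u)$, $1+I(u)$ and $1+J(u)$ are comparable. Any two points are joined by a unique psh geodesic. It has constant speed, it depends continuously on its endpoints, and $E$ is affine along it. All geodesics below are of this kind.

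\item[(F2)] \cite{BBGZ}, \cite[Section 1.2]{BJT} Put $a=2^{-n}$. For potentials in the ball of radius $R$ about $0$,
\[
\int_X|u-v|\,\theta_{w_1}\wedge\dots\wedge\theta_{w_n}
+\Big|\int_Xw\,\big(\MA(u)-\MA(v)\big)\Big|\leq C\,d_1(u,v)^aR^{1-a}.
\]

\item[(F3)] \cite{BBEGZ} For each $q>0$, the integral $\int e^{-qu}\mu$ is bounded on $d_1$-bounded sets. One has $I\leq C(H+1)$, and a $d_1$-bounded set with bounded entropy is relatively compact. One has $I(u,w)\leq C(I(u,v)+I(v,w))$. For potentials with supremum $0$, the conditions $I(u_j,u)\to0$ and $d_1(u_j,u)\to0$ are equivalent.

\item[(F4)] \cite{BB,BDL} The entropy is lower semicontinuous, and the K-energy is convex along geodesics. Every $u$ is a $d_1$-limit of smooth K\"ahler potentials $u_j$ with $H(u_j)\to H(u)$. If $u$ and $\theta$ are invariant under a compact group, the $u_j$ can be chosen invariant \cite{He19}.

\item[(F5)] \cite{GZ,BBGZ} Let $\nu$ be a probability measure which integrates every finite energy potential. Then $\MA(\psi)=\nu$ has a finite energy solution, unique up to a constant. The solutions are exactly the minimizers of $\psi\mapsto\int\psi\,\nu-E(\psi)$.
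\end{itemize}

We give $\bE=\prod_i\cE_i$ the sum of the distances. A geodesic in $\bE$ is a tuple of geodesics.

\begin{lemma}\label{cont}
Put $b=a^2$. Each of the functionals $\mathcal F=\cB_i$ and $\mathcal F=\JJ_\chi(\phi_0)$ is finite on $\bE$. On the ball of radius $R$ about $0$ it satisfies
\begin{equation}\label{holder}
|\mathcal F(\bphi)-\mathcal F(\bphi')|\leq C\,d_1(\bphi,\bphi')^bR^{1-b}.
\end{equation}
For every $u\in\cE_0$ there is a unique $\Psi_i(u)\in\cE_i$ with $\MA_i(\Psi_i(u))=\MA(u)$ and $E_i(\Psi_i(u))=0$. It satisfies
\begin{equation}\label{partner}
d_1(0,\Psi_i(u))\leq C\big(1+d_1(0,u)\big).
\end{equation}
\end{lemma}

\begin{proof}
The difference of $\JJ_\chi+\underline\chi E$ at $u$ and $v$ is $V_0^{-1}\sum_k\int(u-v)\chi\wedge\theta_{0,u}^k\wedge\theta_{0,v}^{n-1-k}$. Since $\pm\chi\leq C\theta_0$, (F2) gives \eqref{holder} for $\JJ_\chi$.

Fix $\epsilon>0$ with $\epsilon\theta_i\leq\theta_0$. For $\psi\in\cH_i$ we have $0<\theta_0+\epsilon\,dd^c\psi\leq C(\theta_i+\theta_{i,\psi})$. By (F1) in $\alpha_0$ and (F2) in $\alpha_i$,
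\[
d_1(\epsilon\psi,\epsilon\psi')\leq C\,d_1(\psi,\psi')^aR^{1-a},
\]
where the left side is computed in $\cE_0$. By density, $\psi\mapsto\epsilon\psi$ maps $\cE_i$ to $\cE_0$ with the same bound. In particular it sends the $R$-ball into the $CR$-ball. Now (F2) in $\alpha_0$ gives \eqref{holder} for $\int\phi_i\MA(\phi_0)$, and hence for $\cB_i$.

It follows that (F5) applies to $\nu=\MA(u)$ and defines $\psi=\Psi_i(u)$. Put $R=d_1(0,u)+d_1(0,\psi)$. Since $\psi-\sup\psi$ is bounded in $L^1$,
\[
I_i(\psi)=\int_X\psi\,(\mu_i-\mu_0)+\int_X\psi\,(\mu_0-\MA(u))\leq C+C\,d_1(0,u)^bR^{1-b}.
\]
Then (F1) and Young's inequality give \eqref{partner}.
\end{proof}

Thus $\cM$ extends to a lower semicontinuous functional on $\bE$. The difference $\cM(\bphi)-H(\phi_0)$ is continuous, and
\begin{equation}\label{growth}
\cM(\bphi)=H(\phi_0)+O\big(d_1(0,\bphi)\big),\qquad \cK_i(u)=H_i(u)+O\big(d_1(0,u)\big).
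\end{equation}
By (F5), replacing $\phi_i$ by $\Psi_i(\phi_0)$ for $i\geq1$ does not increase $\cM$. After this replacement $H_i(\phi_i)\leq H(\phi_0)+C$. The maps $\Psi_i$ preserve smoothness by Yau's theorem \cite{Yau}, and they preserve invariance by uniqueness.

\begin{lemma}\label{convex}
Each $\cB_i$, and hence $\cM$, is convex along geodesics in $\bE$. A smooth solution of \eqref{ccsck} minimizes $\cM$ on $\bE$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat a geodesic $\bphi_t$ with smooth endpoints. It is $C^{1,1}$ in space and time \cite{Ch00,CTW}. Put $t=-\log|z|^2$, and let $\Omega_i\geq0$ be the form $\theta_i+dd^c\phi_{i,t}$ on the product of $X$ with an annulus. The functional $V_0(\cB_i+\underline{\theta_i}E+E_i)$ is the Deligne functional $\langle\phi_i,\phi_0,\dots,\phi_0\rangle$. Its $dd^c$ in $z$ is the fibre integral of $\Omega_i\wedge\Omega_0^n\geq0$ (see \cite{SD}). Since $E$ and $E_i$ are affine, $\cB_i$ is convex.

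Suppose that the initial point $\bphi$ is a solution, with forms $\omega_i$. By \eqref{shift},
\[
\cB_i(\bphi_t)-\cB_i(\bphi)=\JJ_{\omega_i}(\phi_{0,t})-\JJ_{\omega_i}(\phi_0)
+\int_X(\phi_{i,t}-\phi_i)\MA(\phi_{0,t})-E_i(\phi_{i,t})+E_i(\phi_i).
\]
As $t\to0$, the difference quotients of the potentials converge uniformly and the mixed Monge--Amp\`ere measures converge weakly. So the derivative of $\cB_i$ at $t=0$ is given by its first variation. The derivative of $\cK$ is at least its first variation, by \cite[Lemma 3.5]{BB}. By \eqref{var}, the convex function $\cM(\bphi_t)$ is nondecreasing. Hence $\bphi$ minimizes $\cM$ on $\bH$, and on $\bE$ by (F4).
\end{proof}

\subsection{Reduced properness}
The reduced automorphism group $\mathrm{Aut}_r(X)$ is the closed connected subgroup of $\mathrm{Aut}(X)$ whose Lie algebra consists of the holomorphic vector fields with zeros. Fix a compact connected subgroup $K$ which contains a maximal compact torus of $\mathrm{Aut}_r(X)$. Let $T$ be the identity component of the centre of $K$. The usual choices for $K$ are a maximal torus and a maximal compact subgroup, and our theorems hold for every choice. We take the $\theta_i$ to be $K$-invariant, and a superscript $K$ denotes invariant potentials.

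For $g\in\mathrm{Aut}_r(X)$, let $g\cdot u$ be the potential of $g^*\theta_{0,u}$ with the same energy as $u$. This is an isometry of $\cE_0$ \cite{DR}. Put
\[
J_T(u)=\inf_{g\in T_\C}J(g\cdot u),\qquad d_T(u)=\inf_{g\in T_\C}d_1(0,g\cdot u).
\]
The function $d_T$ is $1$-Lipschitz. By (F1), $1+J_T$ and $1+d_T$ are comparable on $\{E=0\}$. Geodesic rays always start at $0$, and we write $\mathcal F\{\bl\}=\lim_{t\to\infty}\mathcal F(\bl_t)/t$ for the slope of a functional along a ray.

\begin{defn}\label{rp}
The coupled K-energy is \emph{reduced proper} if there are $\delta,C>0$ such that
\[
\cM(\bphi)\geq\delta J_T(\phi_0)-C\qquad\text{for all }\bphi\in\bH^K.
\]
The tuple of classes is \emph{geodesically stable} if $\cM\{\bl\}\geq0$ for every geodesic ray $\bl$ in $\bE^K$, with strict inequality whenever $\liminf_{t\to\infty} J_T(\ell_{0,t})/t>0$.
\end{defn}

Properness does not depend on the reference forms. By (F4), the inequality extends to $\bE^K$.

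The variation \eqref{var} is invariant under automorphisms. So pulling back all the forms by $g$ changes $\cM$ by a constant $\kappa(g)$, and $\kappa:\mathrm{Aut}_r(X)\to\R$ is a continuous homomorphism. For $\xi\in\sqrt{-1}\,\mathrm{Lie}(T)$, the forms $\exp(t\xi)^*\theta_i$ define a $K$-invariant geodesic ray with slope $\kappa(\exp\xi)$. Replacing $\xi$ by $-\xi$, we see that $\cM$ is $T_\C$-invariant if all these slopes are nonnegative. This holds if $\cM$ is bounded below on $\bH^K$, and also if the tuple is geodesically stable.

\section{Estimates for the coupled system}

\subsection{The scalar curvature type equation}
For a K\"ahler form $\beta$ in any class, the critical points of $\cK+\JJ_\beta$ solve
\begin{equation}\label{tw}
S(\theta_{0,u})=\tr_{\theta_{0,u}}\beta+c_\beta,\qquad \sup u=0,
\end{equation}
where $c_\beta$ depends only on the classes. We write $\MA(u)=e^F\mu_0$. The following three results are \cite[Theorem 4.1]{CC2}, \cite[Section 3]{CC2} and \cite[Theorem 2.3]{CC3}. The Sasaki versions of the last two are Theorems 2 and 3 of \cite{He}.

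\begin{theorem}[Chen--Cheng]\label{cc}\leavevmode
\begin{enumerate}
\item If $\cK+\JJ_\beta\geq\delta I-C$ on $\cH_0$ with $\delta>0$, then \eqref{tw} has a smooth solution.
\item If $\beta$ stays in a $C^\infty$-compact set of K\"ahler forms, the solutions of \eqref{tw} with bounded entropy form a relatively compact subset of $\cH_0$ in the $C^\infty$ topology.
\item Let $\beta=\beta_0+dd^cf$ with $f$ smooth and $\sup f=0$. For every $1\le p<\infty$ there is $q=q(n,p)$ such that each solution satisfies
\[
\|F+f\|_{W^{1,p}}+\|n+\Delta_{\theta_0}u\|_{L^p}\leq C.
\]
Here $C$ depends only on $p$, $\theta_0$ and upper bounds for $H(u)$, $\max|\beta_0|_{\theta_0}$ and $\int e^{-qf}\mu_0$.
\end{enumerate}
\end{theorem}

We need a version of (1) in which only invariant potentials are tested.

\begin{lemma}\label{inv}
Let $\beta$ and $\chi$ be $\Gamma$-invariant K\"ahler forms, with $\chi\in\alpha_0$. Suppose that $\cK+\JJ_\beta$ is bounded below on $\cH_0^\Gamma$. Then for each $s>0$, equation \eqref{tw} with twisting form $\beta+s\chi$ has a solution in $\cH_0^\Gamma$. This solution minimizes $\cK+\JJ_{\beta+s\chi}$.
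\end{lemma}

\begin{proof}
This is Chen's continuity path. Since the twisting form is K\"ahler, a solution $u_s$ is a minimizer and is unique \cite{BB,BDL}. In particular it is $\Gamma$-invariant. The set of $s>0$ for which $u_s$ exists is open \cite{Ch18}.

We have $\cK+\JJ_\beta\geq H-C(I+1)$, and $\JJ_\chi\geq I/(n+1)-C$ by \eqref{shift} and \eqref{ij}. So $u_s$ exists for large $s$ by Theorem \ref{cc}(1). Now let $s$ stay in a compact subset of $(0,\infty)$. Comparison with $0$ gives $(\cK+\JJ_\beta+s\JJ_\chi)(u_s)\leq0$. The hypothesis then bounds $I(u_s)$, and hence $H(u_s)$. Closedness follows from Theorem \ref{cc}(2).
\end{proof}

\subsection{$L^r$ estimate of $n+\Delta\psi$}

\begin{proof}[Proof of Theorem \ref{lap}]
Put $\omega=\theta+dd^c\psi$ and $U=\tr_\theta\omega$. Operators and norms without a subscript refer to $\theta$. The Aubin--Yau inequality, together with $U^{-1}\leq\tr_\omega\theta$, gives
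\[
\Delta_\omega\log U\geq\frac{\Delta G-\Delta f}{U}-B\tr_\omega\theta,
\]
where $B\geq0$ depends only on the curvature of $\theta$. Since $A\theta+dd^cf\geq0$, we have
\[
\Delta f\leq\tr_\theta(A\theta+dd^cf)\leq U\tr_\omega(A\theta+dd^cf)=U\big(A\tr_\omega\theta+\Delta_\omega f\big).
\]
Put $\Lambda=A+B+1$ and $w=e^{f-\Lambda\psi}U$. Using $\Delta_\omega\psi=n-\tr_\omega\theta$, we get
\begin{equation}\label{l1}
\Delta_\omega w\geq w\,\Delta_\omega\log w\geq e^{f-\Lambda\psi}\Delta G+w\tr_\omega\theta-n\Lambda w .
\end{equation}
The functions $w$ and $U$ are comparable, and so are the volume forms $\omega^n$ and $\theta^n$. The elementary inequalities $n(\omega^n/\theta^n)^{1/n}\leq U\leq(\omega^n/\theta^n)(\tr_\omega\theta)^{n-1}$ give
\begin{equation}\label{l2}
w\geq C^{-1},\qquad \tr_\omega\theta\geq C^{-1}w^{\frac1{n-1}}.
\end{equation}

Let $p=r-\frac1{n-1}\geq2$. Multiply \eqref{l1} by $w^{p-1}$ and integrate against $\omega^n=e^{G-f}\theta^n$:
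\begin{equation}\label{l3}
\int_X\Big((p-1)w^{p-2}|\nabla w|^2_\omega+w^p\tr_\omega\theta\Big)\omega^n
\leq n\Lambda\int_Xw^p\omega^n-\int_Xw^{p-1}e^{G-\Lambda\psi}\Delta G\,\theta^n .
\end{equation}
The factors $e^{f}$ and $e^{-f}$ have cancelled in the last term. Integrating that term by parts, we find that it equals
\[
\int_Xe^{G-\Lambda\psi}\big\langle(p-1)w^{p-2}\nabla w+w^{p-1}\nabla(G-\Lambda\psi),\nabla G\big\rangle\,\theta^n .
\]
Since $|\nabla w|^2\leq U|\nabla w|_\omega^2$, this is at most
\[
(p-1)\int_Xw^{p-2}|\nabla w|_\omega^2\,\omega^n+C\int_Xw^{p-1}\big(|\nabla G|^2+|\nabla\psi||\nabla G|\big)\theta^n .
\]
We insert this in \eqref{l3}, and use \eqref{l2} and H\"older's inequality. As $p+\frac1{2n}\leq r$, we obtain
\[
\|w\|_{L^r}^r\leq C\|w\|_{L^r}^p
+C\|w\|_{L^r}^{p-1}\Big(\|\nabla G\|^2_{L^{2nr}}+\|\nabla\psi\|_{L^r}\|\nabla G\|_{L^{2nr}}\Big).
\]
Linear elliptic theory gives $\|\nabla\psi\|_{L^r}\leq C\|U-n\|_{L^r}\leq C\|w\|_{L^r}$. Therefore $\|w\|_{L^r}^r\leq C\|w\|_{L^r}^p$. Since $r>p$, the theorem follows.
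\end{proof}

\subsection{Higher order estimates for weak solutions}
Put $\rho=\Ric(\theta_0)-\sum_{i\geq1}\theta_i$.

\begin{prop}\label{boot}
Let $\bphi\in\bE$ with $\sup\phi_i=0$ and $\phi_0$ bounded, and put $f=\sum_{i\geq1}\phi_i$ and $\omega_i=\theta_{i,\phi_i}$. Let $G\in W^{1,p}$ for all $p<\infty$. Assume that
\begin{gather}
\MA_i(\phi_i)=e^{G-f}\mu_0\qquad(0\leq i\leq m),\label{w1}\\
n\int_XG\,dd^ch\wedge\omega_0^{n-1}=\int_Xh\,\big(n\rho\wedge\omega_0^{n-1}-c\,\omega_0^n\big)\qquad(h\in C^\infty(X)).\label{w2}
\end{gather}
Then $\bphi$ is a smooth solution of \eqref{ccsck}. Its $C^k$ norms and positive lower bounds for the $\omega_i$ are controlled by $d_1(0,\bphi)$ and the norms $\|G\|_{W^{1,p}}$.
\end{prop}

\begin{proof}
By (F3) and H\"older's inequality, the density $e^{G-f}$ is bounded in $L^2$. By Ko\l odziej's theorem \cite{Ko} and the uniqueness in (F5), the $\phi_i$ are continuous and uniformly bounded.

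Fix $r>2n$. By Richberg's theorem, $f$ is a uniform limit of smooth functions $f_k$ with $dd^cf_k\geq-\sum_{i\geq1}\theta_i$. Choose smooth $G_k\to G$ in $W^{1,2nr}$, normalized so that $e^{G_k-f_k}\mu_0$ has mass one. By Yau's theorem there are $\psi_k\in\cH_i$ with $\MA_i(\psi_k)=e^{G_k-f_k}\mu_0$ and $\sup\psi_k=0$, and they are uniformly bounded. We apply Theorem \ref{lap} with $\theta=\theta_i$, absorbing $\log(\mu_0/\mu_i)$ into $G_k$. It bounds $\psi_k$ in $W^{2,r}$. A subsequence converges uniformly, and its limit solves \eqref{w1}. By uniqueness the limit is $\phi_i$. So each $\phi_i$ is bounded in $W^{2,r}$, and $G-f$ is bounded in $W^{1,r}$.

The theorem of Chen--He \cite{CH} states that, for $r>2n$, a Monge--Amp\`ere equation whose log-density lies in $W^{1,r}$ has a solution in $W^{3,r}$, with a corresponding estimate. By uniqueness, $\phi_0,\dots,\phi_m$ are bounded in $W^{3,r}\subset C^{2,\sigma}$, where $\sigma=1-2n/r$. Then \eqref{w1} gives $\omega_i\geq C^{-1}\theta_i$.

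The form $\omega_0$ is closed and has $W^{1,r}$ coefficients. So \eqref{w2} says that $G$ is a $W^{1,2}$ weak solution of
\begin{equation}\label{w3}
\Delta_{\omega_0}G=\tr_{\omega_0}\rho-c .
\end{equation}
Weak solutions are unique up to a constant, and Schauder theory provides one in $C^{2,\sigma}$. Hence $G$ is bounded in $C^{2,\sigma}$. Then \eqref{w1} bounds the $\phi_i$ in $C^{4,\sigma}$. Alternating between \eqref{w3} and \eqref{w1} gives all higher bounds. Finally $\Ric(\omega_0)=\rho-dd^cG+\sum_{i\geq1}\omega_i$, so \eqref{w3} is the last equation in \eqref{ccsck}.
\end{proof}

\section{Existence and properness}

\subsection{Regularity of minimizers}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $\cM_*=\cM(\bphi)$ be the minimum. It is finite, so $H(\phi_0)<\infty$. Since $\Psi_i(\phi_0)$ is $\Gamma$-invariant, minimality and (F5) give
\begin{equation}\label{same}
\MA_i(\phi_i)=\MA(\phi_0)\qquad\text{for all } i.
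\end{equation}
By (F1), (F3) and \eqref{partner}, $d_1(0,\bphi)$ is bounded in terms of $H(\phi_0)$.

\smallskip
\emph{Step 1: approximation of $\phi_0$ by twisted cscK potentials.}
By (F4) there are $\bpsi^j\in\bH^\Gamma$ with $\sup\psi_i^j=0$, such that $\bpsi^j\to\bphi$ and $\delta_j:=\cM(\bpsi^j)-\cM_*\to0$. Put
\[
\epsilon_j=\sqrt{\delta_j}+\frac1j,\qquad \chi_j=\theta_0+dd^c\psi_0^j,\qquad
\beta_j=\sum_{i\geq1}\big(\theta_i+dd^c\psi_i^j\big).
\]
By \eqref{shift}, the functional $\cM_j(u)=\cM(u,\psi_1^j,\dots,\psi_m^j)$ equals $\cK+\JJ_{\beta_j}$ up to a constant. It is at least $\cM_*$ on $\cH_0^\Gamma$. Lemma \ref{inv} gives $u_j\in\cH_0^\Gamma$ which solves \eqref{tw} with twisting form $\beta_j+\epsilon_j\chi_j$ and minimizes $\cM_j+\epsilon_j\JJ_{\chi_j}$. Comparing $u_j$ with $\psi_0^j$ and using \eqref{ij}, we get
\[
\cM_j(u_j)+\frac{\epsilon_j}{n+1}I(u_j,\psi_0^j)\leq\cM_*+\delta_j .
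\]
Since $\cM_j(u_j)\geq\cM_*$, it follows that $I(u_j,\psi_0^j)\leq(n+1)\sqrt{\delta_j}$ and $\cM_j(u_j)\to\cM_*$. By (F3), $u_j\to\phi_0$ in $d_1$. By Lemma \ref{cont}, $H(u_j)\to H(\phi_0)$.

\smallskip
\emph{Step 2: uniform estimates.}
The twisting form is $\sum_{i\geq1}\theta_i+\epsilon_j\theta_0+dd^cf_j$, where
\[
f_j=\sum_{i\geq1}\psi_i^j+\epsilon_j\psi_0^j .
\]
The $f_j$ are nonpositive and bounded in $L^1$, so $\sup f_j$ is bounded. By (F3) and H\"older's inequality, $\int e^{-qf_j}\mu_0\leq C_q$ for every $q$. Define $G_j$ by $\MA(u_j)=e^{G_j-f_j}\mu_0$. Theorem \ref{cc}(3), applied with $f_j-\sup f_j$, gives
\begin{equation}\label{unif}
\|G_j\|_{W^{1,p}}+\|u_j\|_{W^{2,p}}\leq C_p\qquad(1<p<\infty).
\end{equation}
For large $j$ these constants depend on $\bphi$ only through an upper bound for $H(\phi_0)$. Equation \eqref{tw} reads
\begin{equation}\label{Gj}
n\,dd^cG_j\wedge\theta_{0,u_j}^{n-1}=n(\rho-\epsilon_j\theta_0)\wedge\theta_{0,u_j}^{n-1}-(c-n\epsilon_j)\,\theta_{0,u_j}^n .
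\end{equation}

\smallskip
\emph{Step 3: the limit.}
By \eqref{unif}, along a subsequence $u_j\to\phi_0$ and $G_j\to G$ uniformly, with $\|G\|_{W^{1,p}}\leq C_p$. The currents $\theta_{0,u_j}^k$ then converge weakly to $\omega_0^k$. The $f_j$ converge in $L^1$ to $f=\sum_{i\geq1}\phi_i$, and the $e^{-f_j}$ are bounded in $L^2$. Hence $e^{-f_j}\to e^{-f}$ in $L^1$, and $\MA(\phi_0)=e^{G-f}\mu_0$. With \eqref{same}, this is \eqref{w1}. Testing \eqref{Gj} against a smooth function and passing to the limit gives \eqref{w2}. Proposition \ref{boot} completes the proof.
\end{proof}

\subsection{Properness implies existence}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ in Theorem \ref{main}]
The functional $\cM$ is bounded below on $\bH^K$, so it is $T_\C$-invariant. Take a minimizing sequence $\bphi^j$ in $\bH^K$. After acting by $T_\C$ and adding constants, properness lets us assume that $\phi_0^j$ is $d_1$-bounded. We may also assume that $\phi_i^j=\Psi_i(\phi_0^j)$ for $i\geq1$. By \eqref{partner} and \eqref{growth}, all components are $d_1$-bounded and have bounded entropy. By (F3) a subsequence converges in $\bE^K$. By (F4) the limit minimizes $\cM$ on $\bE^K$. It is a smooth solution by Theorem \ref{reg}.
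\end{proof}

\subsection{Existence implies properness}

\begin{prop}\label{unique}
Two solutions of \eqref{ccsck} differ by an element of $\mathrm{Aut}_r(X)$, and two $K$-invariant solutions differ by an element of $T_\C$. If there is a solution, then there is a $K$-invariant one.
\end{prop}

\begin{proof}
Join two solutions by a geodesic $\bphi_t$, $0\leq t\leq1$, and put $u_t=\phi_{0,t}$. By Lemma \ref{convex}, every $\bphi_t$ minimizes $\cM$ on $\bE$. By \eqref{growth}, $H(u_t)$ is bounded. Theorem \ref{reg}, with $\Gamma$ trivial, shows that the $u_t$ are bounded in every $C^k(X)$ and that $\theta_{0,u_t}\geq C^{-1}\theta_0$.

We claim that $u$ is smooth in $(t,x)$. Since $u$ is $C^{1,1}$, the quotients $D_h=(u_{t+h}-u_t)/h$ satisfy
\[
\|D_h-D_{h/2}\|_{C^0}\leq C|h|,\qquad \|D_h-D_{h/2}\|_{C^{3k}}\leq C_k|h|^{-1}.
\]
Interpolation gives $\|D_h-D_{h/2}\|_{C^k}\leq C_k|h|^{1/3}$. Summing over dyadic $h$ bounds $\dot u_t$ in $C^k(X)$ for every $k$. By interpolation again, $u_t$ and $\dot u_t$ are continuous paths in $C^\infty(X)$. The geodesic equation $\ddot u_t=|\nabla\dot u_t|^2_{\theta_{0,u_t}}$ holds almost everywhere, and the claim follows from it by induction.

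The convex functions $\cK(u_t)$ and $\cB_i(\bphi_t)$ have constant sum, so each is affine. Along a smooth geodesic, the second derivative of $\cK$ is a positive multiple of $\int|\bar\partial\nabla^{1,0}\dot u_t|^2\MA(u_t)$. So the gradient field $Y_t$ defined by $\iota_{Y_t}\theta_{0,u_t}=d^c\dot u_t$ is holomorphic. The flow $g_t$ of $-Y_t$ lies in $\mathrm{Aut}_r(X)$ and satisfies $g_t^*\theta_{0,u_t}=\theta_{0,u_0}$. The other components of a solution are determined by its volume form, so $g_1$ carries one solution to the other.

If both solutions are $K$-invariant, then so is $Y_t$. The Killing field $\sqrt{-1}\,Y_t$ then commutes with $K$. Since $K$ contains a maximal compact torus, this field lies in $\mathrm{Lie}(K)$, and hence in $\mathrm{Lie}(T)$. Thus $g_1\in T_\C$.

For the last assertion we minimize $\JJ_{\theta_0}(\phi_0)$ over all solutions, as in the method of Bando--Mabuchi. A minimizing sequence has bounded entropy by \eqref{ij}, \eqref{partner} and \eqref{growth}. So the minimum is attained, by Theorem \ref{reg}. Along the geodesic above, the second derivative of $\JJ_{\theta_0}$ is a positive multiple of $\int|Y_t|^2_{\theta_0}\MA(u_t)$. The minimizing solution is therefore unique, and hence $K$-invariant.
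\end{proof}

The next lemma serves for both main theorems. Its last assertion is what will allow us to approximate all components of the ray by test configurations.

\begin{lemma}\label{ray}
Suppose that $\cM$ is $T_\C$-invariant and not reduced proper. Then there is a geodesic ray $\bl$ in $\bE^K$ such that, for all $t\geq0$,
\[
\cM(\bl_t)\leq0,\qquad E(\ell_{0,t})=0,\qquad d_T(\ell_{0,t})\geq t-1.
\]
Moreover $\cK_i\{\ell_i\}<\infty$ for $0\leq i\leq m$.
\end{lemma}

\begin{proof}
There are $\bphi^j\in\bH^K$ with $E(\phi_0^j)=0$ and $\cM(\bphi^j)\leq j^{-1}d_T(\phi_0^j)-j$. By invariance we may assume that $t_j:=d_1(0,\phi_0^j)\leq d_T(\phi_0^j)+1$. We may also assume that $\phi_i^j=\Psi_i(\phi_0^j)$ for $i\geq1$. By \eqref{partner} and \eqref{growth}, we have $t_j\to\infty$ and
\[
d_1(0,\bphi^j)\leq Ct_j,\qquad H(\phi_0^j)\leq Ct_j.
\]
All components have the same Monge--Amp\`ere measure, so $\cK_i(\phi_i^j)\leq Ct_j$ for every $i$.

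Let $\bphi^j_t$, $0\leq t\leq t_j$, be the geodesic from $0$ to $\bphi^j$. Its speed is at most $C$. By convexity of $\cM$ and of each $\cK_i$,
\[
\cM(\bphi_t^j)\leq t/j,\qquad \cK_i(\phi^j_{i,t})\leq Ct.
\]
Also $d_T(\phi^j_{0,t})\geq d_T(\phi_0^j)-(t_j-t)\geq t-1$. For fixed $t$, all components have bounded entropy by \eqref{growth}. By (F3) and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly in $t$. The limit is a geodesic ray by (F1), and it has the stated properties by lower semicontinuity.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Uniqueness is part of Proposition \ref{unique}.

Assume (1), and take a $K$-invariant solution as the tuple of reference forms. Then $\min\cM=0$, so $\cM$ is $T_\C$-invariant. If (2) fails, Lemma \ref{ray} gives a $K$-invariant minimizer $\bl_t$, at $t=2$, with $d_T(\ell_{0,t})\geq1$. It is a smooth solution by Theorem \ref{reg}. Proposition \ref{unique} then gives $d_T(\ell_{0,t})=0$, a contradiction.

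Taking slopes shows that (2) implies (3). If (3) holds, then $\cM$ is $T_\C$-invariant and no ray as in Lemma \ref{ray} exists. So (2) holds.
\end{proof}

\section{Existence and uniform K-stability}

In this section $\alpha_i=c_1(L_i)$. A \emph{test configuration} for $(X;L_0,\dots,L_m)$ is a normal compactified test configuration $\cX\to\mathbb P^1$ for $X$, together with $\C^*$-linearized relatively semiample $\mathbb Q$-line bundles $\cL_i$ extending the $L_i$. It is \emph{equivariant} if the action of $K_\C$ extends to these data and commutes with $\C^*$. Separate test configurations for the pairs $(X,L_i)$ give one for the tuple, by pullback to a common model. Put $K^{\log}=K_{\cX/\mathbb P^1}+\cX_{0,\mathrm{red}}-\cX_0$ and
\[
\cM^\NA(\cX;\cL_0,\dots,\cL_m)=\frac{\big(K^{\log}+\sum_{i\geq1}\cL_i\big)\cdot\cL_0^n}{V_0}
+\frac{c\,\cL_0^{n+1}}{(n+1)V_0}-\sum_{i\geq1}\frac{\cL_i^{n+1}}{(n+1)V_i}.
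\]
This is the Donaldson--Futaki invariant of the tuple, with the usual correction for a nonreduced central fibre. Let $J_T^\NA(\cX,\cL_0)$ be Hisamoto's reduced norm \cite{His}. It is the infimum of the non-Archimedean $J$-functional over the twists of $(\cX,\cL_0)$ by rational one-parameter subgroups of $T_\C$.

\begin{defn}\label{uks}
The tuple is \emph{equivariantly uniformly K-stable} if there is $\delta>0$ such that
\[
\cM^\NA(\cX;\cL_0,\dots,\cL_m)\geq\delta J_T^\NA(\cX,\cL_0)
\]
for all equivariant test configurations.
\end{defn}

Each equivariant $(\cX,\cL_i)$ determines a $K$-invariant geodesic ray $\ell_i$, parametrized by $t=-\log|z|^2$. For the resulting ray $\bl$ we have
\begin{equation}\label{slope}
\cM\{\bl\}=\cM^\NA(\cX;\cL_0,\dots,\cL_m),\qquad J_T\{\ell_0\}=J_T^\NA(\cX,\cL_0).
\end{equation}
Indeed, $\cK\{\ell_0\}$ is the non-Archimedean K-energy of $(\cX,\cL_0)$ by \cite[Theorem 1.7]{Li}. The slope of a Deligne functional is the corresponding intersection number \cite[Theorem B]{SD}, so
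\[
\cB_i\{\bl\}=\frac{\cL_i\cdot\cL_0^n}{V_0}-\frac{\underline{\theta_i}\,\cL_0^{n+1}}{(n+1)V_0}-\frac{\cL_i^{n+1}}{(n+1)V_i}.
\]
Adding these gives the first formula in \eqref{slope}. The second is Hisamoto's slope formula \cite{His}; see also \cite{Li}.

We use the following result about a single polarization. For two rays put $d^c_1(\ell,\ell')=\lim_{t\to\infty}d_1(\ell_t,\ell'_t)/t$.

\begin{theorem}[Li, Trusiani]\label{LT}
Let $\ell$ be a geodesic ray in $\cE_i^K$ with $\cK_i\{\ell\}<\infty$. There are $K_\C$-equivariant ample test configurations for $(X,L_i)$ whose rays $\ell^k$ satisfy
\[
d_1^c(\ell^k,\ell)\to0,\qquad \limsup_k\cK_i\{\ell^k\}\leq\cK_i\{\ell\}.
\]
\end{theorem}

This statement combines three results. By \cite[Theorems 1.1 and 1.7]{Li}, the ray $\ell$ is maximal, and the non-Archimedean K-energy of its potential is at most $\cK_i\{\ell\}$. By \cite[Corollary A]{Tru}, this potential is a strong limit of equivariant test configurations, with convergence of the entropy and hence of the K-energy. Finally, strong convergence of non-Archimedean potentials is $d_1^c$-convergence of the associated maximal rays \cite{BBJ,Re}.

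\begin{proof}[Proof of Theorem \ref{ytd}]
If a solution exists, then $\cM$ is reduced proper by Theorem \ref{main}. Stability follows from \eqref{slope}.

Conversely, assume stability with constant $\delta$. The product configurations of a one-parameter subgroup of $T_\C$ and of its inverse have opposite slopes, and both are nonnegative. So $\kappa$ vanishes on $T_\C$, that is, $\cM$ is $T_\C$-invariant. Suppose that $\cM$ is not reduced proper, and let $\bl$ be the ray of Lemma \ref{ray}.

Theorem \ref{LT} applies to every component of $\bl$. Passing to common equivariant models, we obtain test configurations $(\cX^k;\cL_0^k,\dots,\cL_m^k)$ whose rays $\bl^k$ satisfy
\[
\eta_k:=\sum_id_1^c(\ell_i^k,\ell_i)\to0,\qquad \limsup_k\cK\{\ell_0^k\}\leq\cK\{\ell_0\}.
\]
These rays have bounded speed. Applying \eqref{holder} with $R=Ct$ and dividing by $t$ gives $|\cB_i\{\bl^k\}-\cB_i\{\bl\}|\leq C\eta_k^b$. Therefore
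\begin{equation}\label{neg}
\limsup_k\cM^\NA(\cX^k;\cL^k_0,\dots,\cL^k_m)\leq\cM\{\bl\}\leq0 .
\end{equation}
On the other hand $E(\ell_{0,t})=0$, and $E$ and $d_T$ are $1$-Lipschitz. So
\[
d_T\big(\ell^k_{0,t}-E(\ell^k_{0,t})\big)\geq t-1-2d_1(\ell^k_{0,t},\ell_{0,t}).
\]
Taking slopes gives $J_T^\NA(\cX^k,\cL_0^k)\geq C^{-1}(1-2\eta_k)$. Together with \eqref{neg}, this contradicts stability. Hence $\cM$ is reduced proper, and Theorem \ref{main} gives a solution.
\end{proof}

\section{Appendix: B-fields on surfaces}

Let $X$ be a compact K\"ahler surface, $\alpha$ a K\"ahler class, $\mathfrak b\in H^{1,1}(X,\R)$ and $\gamma>0$. Let $\vartheta$ be the argument of $(\mathfrak b+\sqrt{-1}\alpha)^2$. Following \cite{ScS,SS}, one looks for a K\"ahler form $\omega\in\alpha$ and a closed real $(1,1)$-form $B\in\mathfrak b$ such that
\begin{equation}\label{bfield}
\operatorname{Im}\big(e^{-\sqrt{-1}\vartheta}(B+\sqrt{-1}\omega)^2\big)=0,\qquad
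S(\omega)-\gamma\,\frac{\operatorname{Re}\big(e^{-\sqrt{-1}\vartheta}(B+\sqrt{-1}\omega)^2\big)}{\omega^2}=\mathrm{const}.
\end{equation}
The first equation is the deformed Hermitian Yang--Mills equation.

\begin{cor}
Suppose that $\mathfrak b\cdot\alpha\neq0$, so that $\sin\vartheta\neq0$, and put
\[
\alpha_1=\frac{\gamma}{\sin^2\vartheta}\,(\sin\vartheta\;\mathfrak b-\cos\vartheta\;\alpha).
\]
Then \eqref{bfield} has a solution if and only if $\alpha_1$ is K\"ahler and the coupled K-energy of $(\alpha,\alpha_1)$ is reduced proper.
\end{cor}

\begin{proof}
We use the substitution of Jacob--Yau \cite{JY} and Schlitzer--Stoppa \cite{ScS}. Put $\chi=\sin\vartheta\,B-\cos\vartheta\,\omega$. Expanding the squares gives
\[
\chi^2-\omega^2=-\sin\vartheta\,\operatorname{Im}\big(e^{-\sqrt{-1}\vartheta}(B+\sqrt{-1}\omega)^2\big).
\]
So $[\chi]^2=\alpha^2$, and the first equation in \eqref{bfield} is $\chi^2=\omega^2$. When it holds, we have $(B+\sqrt{-1}\omega)^2=e^{\sqrt{-1}\vartheta}\lambda\,\omega^2$ with $\lambda$ real. Taking imaginary parts gives
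\[
\lambda=\frac{\tr_\omega B}{\sin\vartheta}=\frac{\tr_\omega\chi+2\cos\vartheta}{\sin^2\vartheta}.
\]
The form $\chi$ is definite. If it were negative, we would have $\tr_\omega\chi\leq-2$ and so $\lambda<0$, which contradicts $\int\lambda\,\omega^2>0$. Thus \eqref{bfield} is exactly \eqref{ccsck} for $\omega_0=\omega$ and $\omega_1=\gamma\chi/\sin^2\vartheta$. Now apply Theorem \ref{main}.
\end{proof}

When $\mathfrak b\cdot\alpha=0$, the system \eqref{bfield} is of abelian K\"ahler--Yang--Mills type. The scalar curvature is then quadratic in $B$, the equation is no longer of the form \eqref{flex}, and our method does not apply.

\end{document}
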